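\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[Large data scattering for the 2d exponential NLS]
{Global existence and scattering for large solutions of NLS with
exponential nonlinearity, in the plane and outside an obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two dimensional defocusing Schr\"odinger equation with a nonlinearity of
Moser--Trudinger growth is shown to be globally well posed in the energy space,
for data of any size, in the plane and outside any non--trapping obstacle. In
the plane all solutions scatter. The same holds outside a star--shaped obstacle
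if the nonlinearity is at least quintic near the origin.
\end{abstract}

\maketitle

\section{Introduction and main results.}

We consider the Cauchy problem
\begin{equation}\label{nls}
\left\{\begin{array}{rcl}
i\partial_tu+\Delta u&=&F(u)=f(|u|^2)u,\qquad x\in\Omega,\quad t\in\R,\\
u|_{\partial\Omega}&=&0,\\
u(0)&=&u_0\in H^1_0(\Omega).
\end{array}\right.
\end{equation}
Throughout, $\Omega$ is either $\R^2$ or the connected exterior
$\R^2\setminus\Sigma$ of a smooth, compact, non--trapping obstacle. We call
$\nu$ the unit normal pointing into $\Omega$, and say that $\Sigma$ is
star--shaped if $x\cdot\nu\ge0$ on $\partial\Omega$ for some choice of origin.
The two main examples of nonlinearities are
\begin{equation}\label{examples}
f_1(s)=e^{4\pi s}-1,\qquad f_2(s)=e^{4\pi s}-1-4\pi s .
\end{equation}
In general we assume that $f\in C^2([0,\infty))$ and that, for some
$\alpha,\beta>0$,
\begin{equation}\label{hyp}
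f(0)=0,\qquad f'\ge0,\qquad f'(s)\ge\alpha f(s)\ \text{ for }s\ge1,\qquad
|f''(s)|\le\beta e^{\beta s}.
\end{equation}
With $g(s)=\int_0^sf$, the mass and the energy are
$$
M(u)=\int_\Omega|u|^2\,dx,\qquad E(u)=\int_\Omega|\nabla u|^2+g(|u|^2)\,dx .
$$
By Trudinger's inequality, $E$ is finite and continuous on $H^1_0$.

For powers $|u|^{p-1}u$ with $p>3$, scattering in $H^1(\R^2)$ is due to
Nakanishi \cite{N}. Shorter proofs rely on the bilinear virial estimate of
\cite{CGT,PV1}. Planchon and Vega \cite{PV2} extended that estimate to the
exterior of a star--shaped obstacle and obtained scattering there for $p\ge5$;
see \cite{AS} for further powers and obstacles. In two dimensions all of these
equations are energy subcritical. The borderline growth, which plays the role of
the quintic power in three dimensions \cite{B,CKSTT,KVZ}, is the one in
\eqref{examples}.

For this growth the known results concern $\R^2$ and require a bound on the
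energy. Small data were treated in \cite{NO}. Colliander, Ibrahim, Majdoub and
Masmoudi \cite{CIMM} proved global well--posedness for $f_1$ when $E\le1$, the
threshold given by the sharp Moser--Trudinger inequality. They called the range
$E>1$ supercritical, and showed that the flow is not uniformly continuous there.
Scattering for $f_2$ was proved in \cite{IMMN} when $E<1$, and in \cite{BIP} for
radial data with $E=1$. For the corresponding wave equation, Struwe \cite{S2}
obtained global smooth solutions at every energy by an analysis on light cones.
As far as we know, global existence for \eqref{nls} with $E>1$ has remained
open, even for smooth radial data in $\R^2$. In this paper the energy is
arbitrary.

We first fix some notation. We write $\|\cdot\|_p$ for the norm of
$L^p(\Omega)$, $L^pL^q$ for $L^p_tL^q_x$, $\Delta$ for the Dirichlet Laplacian,
and $H^s_D$ for the domain of $(1-\Delta)^{s/2}$. A \emph{solution} on an
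interval $I$ is a function $u\in C(I;H^1_0)$ which satisfies Duhamel's formula
and
\begin{equation}\label{class}
e^{K\|u(t)\|_\infty^2}\in L^1_{\rm loc}(I)\quad\text{for every }K>0 .
\end{equation}
In particular $F(u)\in L^1_{\rm loc}(I;H^1_0)$. Outside an obstacle, the only
Strichartz estimate that we use is
\begin{equation}\label{str}
\|e^{it\Delta}\phi\|_{L^4(\R;L^8)}\le C\|\phi\|_{H^{1/4}_D}.
\end{equation}
It is classical in $\R^2$. It is proved in \cite[Theorem 3]{PV2} for
star--shaped obstacles, and for all non--trapping obstacles it is the case $n=2$,
$(p,q)=(4,8)$ of the first theorem of \cite{BSS}. Its nonlinear counterpart is
the following.

\begin{theorem}\label{ThPV}
Assume that $\Omega=\R^2$ or that $\Sigma$ is star--shaped. Every solution on an
interval $I$ satisfies
$$
\|u\|_{L^4(I;L^8)}^4\le C\sup_I\|u\|_2^3\|\nabla u\|_2 .
$$
\end{theorem}

For powers this is the estimate of \cite{CGT,PV1,PV2}. We include a proof along
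the lines of \cite{PV2} only because our nonlinearity is different. By itself
Theorem \ref{ThPV} says little about \eqref{nls}, since an $L^8$ norm does not
see the small sets on which $e^{4\pi|u|^2}$ is large.

Our main new estimate controls $F(u)$ in $L^1_{t,x}$ on those sets. It uses a
feature of dimension two: each dyadic frequency of a function bounded in $H^1$
contributes $O(1)$ to its height. Up to a negligible set, wherever $|u|\sim a$
there are about $a^2$ scales $r$ which carry an energy $O(a^{-2})$ and
nevertheless contribute about $1/a$ to the height. Fix one such scale, and cut
time into intervals on which the large part of $F(u)$ has $L^1_{t,x}$ norm about
$r^2/a$. On each interval the frequency $1/r$ evolves almost linearly, so by
\eqref{str} it concentrates in a bounded number of parabolic cylinders. A
Morawetz inequality shows that these cylinders carry only a small fraction of
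that $L^1_{t,x}$ norm. Averaging over the scales, the norm is bounded by a small
multiple of itself plus harmless terms. This leads to the main theorem.

\begin{theorem}\label{Main}
Assume \eqref{hyp}.

{\rm(i)} For every $u_0\in H^1_0(\Omega)$, problem \eqref{nls} has a unique
solution on $\R$. It conserves mass and energy, and $u_0\mapsto u$ is continuous
from $H^1_0$ to $C([-T,T];H^1_0)$ for every $T$.

{\rm(ii)} Assume that $\Omega=\R^2$, or that $\Sigma$ is star--shaped and
$f'(0)=0$. Then $u\in L^4(\R;L^\infty)$, $F(u)\in L^1(\R;H^1_0)$, and there are
unique $u_\pm\in H^1_0$ such that
$$
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{H^1}=0 .
$$
\end{theorem}

Thus in the plane both equations in \eqref{examples} scatter for all data. The
link between the $L^1_{t,x}$ estimate and Theorem \ref{Main} is a stability
property in which only \emph{one} of the two solutions has to be under control.

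\begin{theorem}\label{Stab}
There is $K=K(f)$, and for each $B\ge1$ there is $C=C(B,f,\Omega)$, with the
following property. If $u,w$ are solutions on a compact interval $I$, both
bounded by $B$ in $H^1$, then for every $t_0\in I$
$$
\sup_{I}\|u-w\|_2\le
2\exp\Big(C\int_Ie^{K\|w(t)\|_\infty^2}\,dt\Big)\|u(t_0)-w(t_0)\|_2 .
$$
\end{theorem}

If $u$ ceased to exist at a time $T$, we would take for $w$ the local solution
issued from a weak limit of $u(t)$ at $T$, and Theorem \ref{Stab} would give
$u=w$. The relative energy method \cite{S1} does not give this, since it
requires that no energy be lost in the weak limit. Scattering follows from the
same argument at $T=\infty$.

\begin{remark}
Theorem \ref{Main} is compatible with the instability found in \cite{CIMM}: the
flow is continuous, but not uniformly so on bounded sets. It also gives global
regularity. If $u_0\in H^2\cap H^1_0$, apply Theorem \ref{Stab} to $u$ and its
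time translates. Since $F(u)\in C(\R;L^2)$ by Trudinger's inequality, one finds
$\partial_tu,\Delta u\in L^\infty_{\rm loc}(\R;L^2)$.
\end{remark}

\begin{remark}
Morawetz inequalities localized in space and in frequency go back to Bourgain
\cite{B} and to \cite{CKSTT}. Cutting time into intervals which depend on the
frequency is in the spirit of Dodson's long time Strichartz estimates \cite{D}.
We use no induction on energy and no profile decomposition. The main theorem of
\cite{D} is needed only for part {\rm(ii)} when $f'(0)>0$.
\end{remark}

In Section \ref{S2} we prove Theorem \ref{Stab}, then Theorem \ref{ThPV}, and
finally Theorem \ref{Main}.

\section{Proofs.}\label{S2}

We begin with the lemmas needed for Theorem \ref{Stab}. Implicit constants depend
on $\Omega$ and $f$, and on $B$ once a bound $B\ge1$ for the $H^1$ norms is given.
By \eqref{hyp} there is $K_0$ such that
\begin{equation}\label{DF}
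|DF(z)|\lesssim e^{K_0|z|^2},\qquad
\big|D\big(F(z)-f'(0)|z|^2z\big)\big|\lesssim|z|^4e^{K_0|z|^2}.
\end{equation}
For integers $k\ge0$ we set
$$
r_k=2^{-k},\qquad S_k=e^{r_k^2\Delta},\qquad D_k=S_{k+1}-S_k,\qquad
\gamma_k(\phi)=r_k^{-1}\|(1-S_k)\phi\|_2 .
$$
The kernel of $S_k$ is symmetric, nonnegative, and bounded by the free heat
kernel. Hence $S_k$ is a contraction on every $L^p$, and maps $L^p$ to $L^q$ with
norm $O(r_k^{2/q-2/p})$ for $p\le q$. By the spectral theorem,
$\|(1-S_k)\phi\|_2$ decreases with $k$, and
\begin{equation}\label{gamma}
\gamma_k(\phi)\le\|\nabla\phi\|_2,\qquad
\sum_k\gamma_k(\phi)^2\lesssim\|\nabla\phi\|_2^2 .
\end{equation}

\begin{lemma}\label{Lheat}
With $r=r_k$ we have
\begin{gather}
r^{-1}\|D_k\phi\|_2+\|D_k\phi\|_\infty+r\|\nabla D_k\phi\|_\infty
+r^2\|\Delta D_k\phi\|_\infty\lesssim\gamma_k(\phi),\label{h1}\\
\|e^{it\Delta}D_k\phi\|_{L^4L^\infty}\lesssim r^{1/2}\gamma_k(\phi),\label{h2}\\
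\|e^{it\Delta}D_k\phi\|_\infty\lesssim r^{-2}\|\phi\|_1,\qquad
r\|\nabla S_k\phi\|_\infty\lesssim\|\phi\|_{H^1}.\label{h3}
\end{gather}
\end{lemma}

\begin{proof}
Elliptic regularity and the inequality
$\|\nabla\psi\|_\infty\lesssim\|\psi\|_2^{1/3}\|\psi\|_{H^3}^{2/3}$ give
$\|\nabla S_k\phi\|_\infty\lesssim r^{-2}\|\phi\|_2$. The symbol of $D_k$ is
$e^{-r^2\lambda/4}(1-e^{-3r^2\lambda/4})$. Therefore $D_k=S_{k+2}\widetilde D_k$
with $\|\widetilde D_k\phi\|_{H^s_D}\lesssim r^{1-s}\gamma_k(\phi)$ for
$0\le s\le2$. The mapping properties of $S_{k+2}$ and \eqref{str} now give
\eqref{h1} and \eqref{h2}. For the first bound in \eqref{h3}, factor out
$S_{k+2}$ on both sides. For the second, write $S_k=S_0+\sum_{l<k}D_l$ and use
\eqref{h1}.
\end{proof}

\begin{lemma}\label{Llong}
Let $r=r_k$, and let $v\in C(I;H^1_0)$ satisfy $\|v(t)\|_{H^1}\le 2B$,
$\|v(t)\|_2\le2Br$ and $(i\partial_t+\Delta)v=N_1+N_2$. Then
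$$
\|v\|_{L^4L^8}^4\lesssim r^3+r\|N_1\|_{L^1L^1}+r^2\|N_2\|_{L^1L^2}.
$$
If $\Omega=\R^2$, the same bound holds for $\|v\|_{L^3L^6}^3$.
\end{lemma}

\begin{proof}
Write $v=S_kv+\sum_{l\ge k}D_lv$. Let $T_l=D_l$, or $T_l=S_k$ with $l=k$. Then
$$
\|T_lv\|_{H_D^{1/4}}\lesssim r_l^{3/4},\qquad
\|T_l(N_1+N_2)\|_{H_D^{1/4}}\lesssim
r_l^{3/4}\big(r_l^{-2}\|N_1\|_1+r_l^{-1}\|N_2\|_2\big).
$$
Cut $I$ into as few intervals as possible on which the last bracket has integral
at most $1$. On each of them $\|T_lv\|_{L^4L^8}^4\lesssim r_l^3$, by \eqref{str}
and Duhamel's formula. So on $I$
$$
\|T_lv\|_{L^4L^8}^4\lesssim r_l^3+r_l\|N_1\|_{L^1L^1}+r_l^2\|N_2\|_{L^1L^2},
$$
and the fourth roots are summable in $l$. In $\R^2$ one argues in the same way
from $\|e^{it\Delta}\phi\|_{L^3L^6}\lesssim\|\phi\|_2$.
\end{proof}

Next we recall the virial identity. If $(i\partial_t+\Delta)v=N$ with Dirichlet
conditions, and $X$ is a smooth vector field, bounded together with its
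derivatives, then
\begin{multline}\label{virial}
\frac d{dt}\im\int\bar v\,X\cdot\nabla v
=2\re\int\partial_iX_j\,\partial_i\bar v\,\partial_jv
-\frac12\int|v|^2\Delta\dv X\\
+\int_{\partial\Omega}(X\cdot\nu)|\partial_\nu v|^2
+\re\int\bar N\,(2X\cdot\nabla v+v\dv X).
\end{multline}
We only use it when $X\cdot\nu\ge0$, after dropping the boundary term and
integrating in time. That inequality holds for $v\in C(I;H^1_0)$ and
$N\in L^1L^2$: apply it to $S_lv$ and let $l\to\infty$.

Let now $u$ be a solution on a compact interval $I$, with $\|u(t)\|_{H^1}\le B$.
Given a measurable function $A(t)\ge1$, we split the nonlinearity at height
$A(t)$:
\begin{equation}\label{split}
F(u)=L+H,\qquad L=f\big(\min(|u|,A)^2\big)u,\qquad
H=\big(f(|u|^2)-f(A^2)\big)_+u .
\end{equation}
By \eqref{class}, $L\in L^1L^2$ and $H\in L^1L^1\cap L^1L^2$. We fix an integer
$j\ge0$. For $k\ge j$ and $J\subset I$ we define
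$$
\sigma_k(J)=\int_J\Big(r_k^{-2}\|H\|_1+r_k^{-1}\|(1-S_j)L\|_2\Big)\,dt .
$$

\begin{lemma}\label{Lmor}
Let $k\ge j$, $r=r_k$, $x_0\in\R^2$, and let $J\subset I$ be an interval with
$|J|\le r^2$. Then
$$
\int_J\int_{\{|x-x_0|\le r,\ |S_ku|\le|u|/2\}}|u||H|\,dx\,dt
\lesssim r^2\Big(\sup_J\gamma_k(u)+r+\sigma_k(J)\Big),
$$
with a constant independent of $A$.
\end{lemma}

\begin{proof}
If $\Omega=\R^2$ let $Z=0$. Otherwise let $Z$ be a large multiple of the gradient
of the Green function of $\Omega$ with pole at infinity. It is bounded together
with its derivatives, $\dv Z=0$, and by Hopf's lemma we can arrange
$Z\cdot\nu\ge1$. Set
$$
X=r\Big(\nabla\sqrt{r^2+|x-x_0|^2}+Z\Big).
$$
Then $X\cdot\nu\ge0$, $|X|\lesssim r$, $|\Delta\dv X|\lesssim r^{-2}$, and the
symmetric matrix $\nabla X$ is bounded below by $-Cr$. Moreover $0\le\dv X\le2$,
and $\dv X\ge1/2$ for $|x-x_0|\le r$.

We apply \eqref{virial} to $v=u-b$, where $b=S_ku$. Here
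$$
N=H-S_kH+(1-S_k)L .
$$
Let $\gamma=\sup_J\gamma_k(u)\le B$. The momentum on the left of \eqref{virial} is
$O(r^2\gamma)$. After integration over $J$, the first two terms on the right are
at least $-Cr^2(r+\gamma^2)$. Since $\|2X\cdot\nabla v+v\dv X\|_2\lesssim r$ and
$\|S_kH\|_2\lesssim r^{-1}\|H\|_1$, the last two terms of $N$ contribute
$O(r^2\sigma_k(J))$.

It remains to consider $H$. At a fixed time let $h(s)=(f(s)-f(A^2))_+$ and
$W(z)=\int_0^{|z|^2}h$. Then $\nabla W(u)=2\re(\bar H\nabla u)$, so that
\begin{equation}\label{press}
\re\int\bar H(2X\cdot\nabla v+v\dv X)
=\int\big(\re\bar H(u-b)-W(u)\big)\dv X-2\re\int\bar H\,X\cdot\nabla b .
\end{equation}
The last term is $O(\|H\|_1)$ by \eqref{h3}. The function $W$ is nonnegative and
convex on $\mathbb C$, and hence
$$
2\re\bar H(u-b)\ge W(u)-W(b)\ge-W(b).
$$
By \eqref{hyp} we have $h'\ge\alpha h$, which gives
$\alpha W(u)\le h(|u|^2)\le|H|$. Since $W(0)=0$, Jensen's inequality gives
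$W(b)\le S_k(W(u))$. Therefore
$$
\int W(b)\le\int W(u)\lesssim\|H\|_1 .
$$
Finally $\re\bar H(u-b)\ge|u||H|/2$ wherever $|b|\le|u|/2$. So \eqref{press} is at
least
$$
\frac14\int_{\{|x-x_0|\le r,\ |b|\le|u|/2\}}|u||H|\,dx-C\|H\|_1,
$$
and the lemma follows.
\end{proof}

We come to the main estimate. Its constants do not depend on the length of $I$.

\begin{proposition}\label{Pmain}
There are $a_*$ and $C$, depending only on $B,f,\Omega$, with the following
property. Let $a_0\ge a_*$ and $\mu=r_j$, and assume that
$A(t)\ge\max(a_0,8\|S_ju(t)\|_\infty)$ on $I$. Then
$$
\|H\|_{L^1L^1}\le Ca_0^{-1/2}\big(\mu^2+\mu\|(1-S_j)L\|_{L^1L^2}\big).
$$
\end{proposition}

\begin{proof}
Let
$$
\Theta=\mu^2+\|H\|_{L^1L^1}+\mu\|(1-S_j)L\|_{L^1L^2}<\infty ,
$$
so that $r_k^2(1+\sigma_k(I))\le\Theta$ for all $k\ge j$. For $a\ge4$ let $U_a$ be
the set of points of $I\times\Omega$ where $|u|>A(t)$ and $a<|u|\le2a$. We will
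show that
\begin{equation}\label{level}
\iint_{U_a}|H|\lesssim a^{-1/2}\Theta .
\end{equation}
Summing over $a=a_0,2a_0,4a_0,\dots$ then gives
$\|H\|_{L^1L^1}\lesssim a_0^{-1/2}\Theta$, which proves the proposition if $a_*$
is large.

\smallskip
\emph{Step 1: very small scales.} Choose $C_1=C_1(f)\ge1$ such that
$|F(z)|\lesssim a^{-1}4^{C_1a^2}$ for $|z|\le2a$. Set $n=j+\lceil C_1a^2\rceil$
and $v=(1-S_n)u$. At each time, the set $\{|v|\ge1\}$ has measure at most
$\min(\|v\|_2^2,\|v\|_8^8)\le\|v\|_2\|v\|_8^4$. By Lemma \ref{Llong}, its measure
in space--time is $O(r_n^2\Theta)$. Its contribution to \eqref{level} is thus
$O(a^{-1}\Theta)$. We call $U_a'$ the rest of $U_a$.

\smallskip
\emph{Step 2: many scales are concentrated at each point.} For a large constant
$R$ and $j\le k<n$, let $G_k$ be the set of $(t,x)\in U_a'$ such that
$$
|S_ku(t,x)|\le\frac a2,\qquad |D_ku(t,x)|\ge\frac1{Ra},\qquad
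\gamma_k(u(t))\le\frac Ra .
$$
Fix a point of $U_a'$. There $|S_ju|\le A/8\le a/4$, while $|S_nu|>a-1>a/2$. Let
$k_*\le n$ be the first index after $j$ with $|S_{k_*}u|>a/2$. Then
$$
\sum_{j\le k<k_*}|D_ku|\ge\frac a4 .
$$
The terms with $|D_ku|<1/(Ra)$ add up to at most $2C_1a/R$. By \eqref{h1} and
\eqref{gamma}, those with $\gamma_k>R/a$ add up to at most
$C(a/R)\sum\gamma_k^2\lesssim a/R$. We fix $R=R(B,f,\Omega)$ so that the remaining
terms add up to at least $a/8$. Each of them is $O(R/a)$, and its index $k$ is
such that our point lies in $G_k$. Hence
\begin{equation}\label{many}
\sum_{j\le k<n}\mathbf 1_{G_k}\gtrsim a^2\qquad\text{on }U_a' .
\end{equation}

\smallskip
\emph{Step 3: one scale.} Fix $k$, and let $r=r_k$. For a small constant
$\varepsilon$, cut $I$ into at most $1+a\sigma_k(I)/\varepsilon$ intervals $J$
with $\sigma_k(J)\le\varepsilon/a$. Suppose that $G_k$ meets $J\times\Omega$. Then
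$\gamma_k(u(t_*))\le R/a$ for some $t_*\in J$.

We first check that $\gamma_k(u)$ stays small on $J$. For $l\ge k$ and $t\in J$,
Duhamel's formula for $S_l(1-S_k)u$ gives
$$
\|(1-S_k)u(t)\|_2\le Br_l+\|S_l(1-S_k)u(t)\|_2
\lesssim r_l+\frac ra+\frac{r^2}{r_l}\sigma_k(J).
$$
Taking $r_l\sim ra^{-1/2}$ we obtain
\begin{equation}\label{small}
\sup_J\gamma_k(u)\lesssim a^{-1/2}.
\end{equation}

Next let $\ell(t)=e^{i(t-t_*)\Delta}D_ku(t_*)$ for $t\in\R$, extended by zero
outside $\Omega$. By \eqref{h1}, \eqref{h3} and Duhamel's formula,
$|D_ku-\ell|\le C\sigma_k(J)$ on $J\times\Omega$. We fix $\varepsilon=1/(2CR)$, so
that $|\ell|\ge1/(2Ra)$ on $G_k\cap(J\times\Omega)$. On the other hand,
\eqref{h1} and \eqref{h2} give
$$
r|\nabla\ell|+r^2|\partial_t\ell|\lesssim a^{-1},\qquad
\iint|\ell|^6\le\|\ell\|_{L^4L^\infty}^4\|\ell\|_{L^\infty L^2}^2
\lesssim r^4a^{-6}.
$$
Use the distance $\max(|x-x'|,|t-t'|^{1/2})$ on space--time. By the first bound,
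each point of $G_k\cap(J\times\Omega)$ is the center of a ball of radius $cr$ on
which $|\ell|\gtrsim1/a$. By the second, an $r/2$--separated family of such points
has $O(1)$ elements. So $G_k\cap(J\times\Omega)$ is covered by $O(1)$ cylinders
$J'\times\{|x-x_0|\le r\}$ with $J'\subset J$ and $|J'|\le r^2$.

On $G_k$ we have $|S_ku|\le|u|/2$ and $|u|>a$. Lemma \ref{Lmor} and
\eqref{small} therefore give
$$
\iint_{G_k\cap(J\times\Omega)}|H|\lesssim a^{-1}r^2(a^{-1/2}+r).
$$
Summing over the intervals $J$,
\begin{equation}\label{one}
\iint_{G_k}|H|\lesssim(a^{-1/2}+r_k)\Theta .
\end{equation}

Since $n-j\lesssim a^2$, we conclude from \eqref{many} and \eqref{one} that
$$
\iint_{U_a'}|H|\lesssim a^{-2}\sum_{j\le k<n}(a^{-1/2}+r_k)\Theta
\lesssim a^{-1/2}\Theta .
$$
Together with Step 1, this is \eqref{level}.
\end{proof}

\begin{proposition}\label{Pdiff}
There is $a_1=a_1(B,f,\Omega)$ with the following property. Let $u,w$ be as in
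Theorem \ref{Stab}, and split $F(u)=L+H$ at height $A(t)=a_1+8\|w(t)\|_\infty$.
Set
$$
d=u-w,\qquad m=\sup_I\|d\|_2,\qquad
\Psi=\|L-F(w)\|_{L^1L^2}+m\|F(w)\|_{L^1H^1}.
$$

{\rm(a)} If $\Psi\le m/8$, then $m\le2\|d(t_0)\|_2$ for every $t_0\in I$.

{\rm(b)} We have $\|d\|_{L^4L^8}^4\lesssim m^3+m^2\Psi$. If $\Omega=\R^2$, the same
bound holds for $\|d\|_{L^3L^6}^3$.
\end{proposition}

\begin{proof}
We may assume $m>0$. Choose $j\ge0$ such that $\mu=r_j\in[m/(2B),m/B)$. Then
$$
\|S_ju\|_\infty\le\|w\|_\infty+Cm/\mu\le\|w\|_\infty+2CB,
$$
and $\|(1-S_j)L\|_{L^1L^2}\le\Psi$ by \eqref{gamma}. So Proposition \ref{Pmain}
applies if $a_1=a_0+16CB$ with $a_0\ge a_*$, and it gives
\begin{equation}\label{Hd}
\|H\|_{L^1L^1}\lesssim a_0^{-1/2}\mu(m+\Psi).
\end{equation}
Now $(i\partial_t+\Delta)d=H+(L-F(w))$, so (b) follows from Lemma \ref{Llong}
with $r=\mu$.

For (a), choose $k$ with $\mu/(32B)<r_k\le\mu/(16B)$. Then
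$\|(1-S_k)d\|_2\le m/8$, and Duhamel's formula for $S_kd$ yields
$$
m\le\|d(t_0)\|_2+\frac m8+Cr_k^{-1}\|H\|_{L^1L^1}+\Psi .
$$
By \eqref{Hd} we can fix $a_0$ so that the third term on the right is at most
$(m+\Psi)/8$. Then $m\le\|d(t_0)\|_2+m/4+2\Psi$, and (a) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Stab}]
The map $z\mapsto f(\min(|z|,A)^2)z$ agrees with $F$ for $|z|\le A$, and has
Lipschitz constant $O(e^{K_0A^2})$. With $K=128K_0$ we get
\begin{equation}\label{lip}
\|L-F(w)\|_2+m\|F(w)\|_{H^1}\lesssim m\,e^{K\|w\|_\infty^2}.
\end{equation}
So Proposition \ref{Pdiff}(a) applies on every interval on which
$\int e^{K\|w\|_\infty^2}\,dt$ is smaller than a constant depending only on
$B,f,\Omega$. We cut $I$ into such intervals, starting from $t_0$, and iterate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThPV}]
The tensor product, the reflected weight and the four dimensional weight used
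below come from \cite{PV2}. Extend $u$ by zero, and set $\rho=|u|^2$ and
$V(x,y)=u(x)u(y)$. We apply \eqref{virial} to $V$ on $\Omega\times\Omega$, with
$X=\nabla q$ for a smooth, convex, Lipschitz function $q(x,y)=q(y,x)$. The
nonlinear term equals
$$
2\iint\Delta_xq\,\big(\rho f(\rho)-g(\rho)\big)(x)\,\rho(y)\,dx\,dy,
$$
and is nonnegative because $f'\ge0$. Let $\mathcal B(q)$ be the sum of the first
two terms on the right of \eqref{virial}.

Let $\varphi(z)=(\delta^2+|z|^2)^{1/2}$ with $0<\delta\le1$, and write
$\varphi''[\xi]=\partial_i\partial_j\varphi(x-y)\xi_i\bar\xi_j$. For a product
$u_1(x)u_2(y)$ and the weight $\varphi(x-y)$, integration by parts gives
\begin{align*}
\tfrac12\mathcal B&=\iint\varphi''[u_2\nabla u_1-u_1\nabla u_2]
+\iint\Delta\varphi(x-y)\,\nabla|u_1|^2\cdot\nabla|u_2|^2\\
&=\iint\varphi''[\bar u_2\nabla u_1+u_1\nabla\bar u_2].
\end{align*}
The second line, with $u_2(y)=u(-y)$, shows that $\mathcal B(\varphi(x+y))\ge0$.
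The Fourier transform of $\Delta\varphi$ is
$2\pi e^{-\delta|\xi|}(|\xi|^{-1}+\delta)$, so the first line shows that
\begin{equation}\label{coer}
\mathcal B(\varphi(x-y))\gtrsim\int|\xi|e^{-\delta|\xi|}|\hat\rho(\xi)|^2\,d\xi .
\end{equation}
If $\Omega=\R^2$ we take $q=\varphi(x-y)$.

In the presence of an obstacle, choose a smooth function $\psi$, supported in a
ball $\{|x|<R_0\}$, with $\partial_\nu\psi=1$ on $\partial\Omega$. For small
$\eta>0$ set
$$
\kappa(x)=\big(1+|x|^2+\eta\psi(x)\big)^{1/2},\qquad
q_\eta(x,y)=\big(\kappa(x)^2+\kappa(y)^2\big)^{1/2}.
$$
The function $\kappa$ is convex, uniformly so on $\{|x|\le R_0\}$. Hence $q_\eta$
is convex, and the first term of $\mathcal B(q_\eta)$ is at least
$c\iint_{|x|\le R_0}|\nabla u(x)|^2\rho(y)\langle y\rangle^{-1}$. In $\R^4$ we have
$\Delta^2q_0\le0$. The difference $q_\eta-q_0$ vanishes unless $|x|\le R_0$ or
$|y|\le R_0$, and its derivatives are $O(\eta/q_0)$. So the second term of
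$\mathcal B(q_\eta)$ is at least
$-C\eta\iint_{|x|\le R_0}\rho(x)\rho(y)\langle y\rangle^{-1}$. By Poincar\'e's
inequality we can fix $\eta$ so that $\mathcal B(q_\eta)\ge0$.

For $x\in\partial\Omega$ we have $\nu\cdot\nabla_xq_\eta\ge\eta/(2q_\eta)$, because
$x\cdot\nu\ge0$. Since $\nabla\varphi$ is odd, we also have
$|\nabla\varphi(x-y)+\nabla\varphi(x+y)|\lesssim\langle y\rangle^{-1}$ there,
uniformly in $\delta$. Therefore the boundary term is nonnegative for
$$
q=\varphi(x-y)+\varphi(x+y)+C_2q_\eta
$$
if $C_2$ is large.

In both cases we find that the time integral of the right side of \eqref{coer} is
at most $C\sup_I\|u\|_2^3\|\nabla u\|_2$. We let $\delta\to0$ and apply the
embedding $\dot H^{1/2}(\R^2)\subset L^4(\R^2)$ to $\rho$.
\end{proof}

The last ingredient is the local theory. It is the fixed point argument of
\cite{CIMM}, in which only the high frequencies of the datum need to be small.

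\begin{lemma}\label{Lloc}
Let $\phi\in H^1_0$.

{\rm(a)} There is a solution with $u(0)=\phi$ on a neighborhood of $t=0$.
Solutions are determined by their data, and conserve $M$ and $E$.

{\rm(b)} Assume that $f'(0)=0$ or $\Omega=\R^2$. On some interval $[T,\infty)$
there is a solution $w$ such that $\|w(t)-e^{it\Delta}\phi\|_{H^1}\to0$,
$F(w)\in L^1H^1$, and
$$
\int_T^\infty\|w\|_\infty^4e^{K\|w\|_\infty^2}\,dt<\infty\quad\text{for every }K .
$$
If $\Omega=\R^2$, then also $w\in L^3L^6$.
\end{lemma}

\begin{proof}
Let
$\|\psi\|_Y=\|S_0\psi\|_\infty+\sum_k2^{k/4}\|D_k\psi\|_\infty\ge\|\psi\|_\infty$.
By \eqref{str} and \eqref{h2},
$\|e^{it\Delta}\psi\|_{L^4Y}\lesssim\|\psi\|_{H^1}$. Suppose that
$\|\psi\|_{H^1}\le B$ and $\sum_{k\ge k_0}\gamma_k(\psi)^2\le\eta^2$. By
\eqref{h1}, for every $n$,
$$
\|\psi\|_\infty\le C(B,k_0)+C\eta\sqrt n+2^{-n/4}\|\psi\|_Y,
$$
where the second constant depends only on $\Omega$. We take
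$n=\lceil4\log_2(2+\|\psi\|_Y)\rceil$. If $\eta\le\eta(K)$, we obtain
\begin{equation}\label{log}
e^{(K+1)\|\psi\|_\infty^2}\le C(1+\|\psi\|_Y),\qquad
\|\psi\|_\infty^4e^{K\|\psi\|_\infty^2}\le C\|\psi\|_Y^4,
\end{equation}
with $C=C(K,B,k_0)$. The second bound follows from the first when
$\|\psi\|_Y\ge1$, and is obvious otherwise.

We look for $u=e^{it\Delta}\phi+z$, with $z$ in the closed ball of radius $\delta$
of $L^\infty H^1_0\cap L^4Y$. This ball is complete for the distance of
$L^\infty L^2$. By \eqref{gamma}, if $k_0$ is large and $\delta$ is small, then
\eqref{log} with $K=K_0$ applies to $u(t)$ for almost every $t$.

Let $\Lambda(t)$ be the supremum of $|DF|$ on the disk of radius
$\|u(t)\|_\infty$, so that $\|F(u)\|_{H^1}\le\Lambda\|u\|_{H^1}$. By \eqref{DF}
and \eqref{log}, $\int_I\Lambda\le C|I|^{3/4}$ on a short interval $I$. If
$f'(0)=0$ and $T$ is large, we have instead
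$\int_T^\infty\Lambda\le C\|u\|_{L^4Y}^4\le C\delta^4$. In both cases the Duhamel
map, based at $0$ or at $\infty$, is a contraction of the ball.

If $\Omega=\R^2$ and $f'(0)>0$, for part (b) we add $L^3W^{1,6}$ to the norm
defining the ball and $L^3L^6$ to the distance. The cubic term is then bounded in
$L^1H^1$ by $C\|u\|_{L^3W^{1,6}}^3\le C\delta^3$, with Lipschitz constant
$C\delta^2$. The rest of $F$ is treated as before, by \eqref{DF}.

The fixed point satisfies $F(u)\in L^1H^1_0$, so $e^{-it\Delta}u(t)$ stays in a
compact subset of $H^1_0$. Hence \eqref{log} applies to $u(t)$ for every $K$, with
$k_0$ depending on $K$. This gives \eqref{class} and the integrability in (b).

Uniqueness follows from Theorem \ref{Stab}, and conservation of mass is immediate.
For the energy we compute
$$
\frac d{dt}E(S_ku)=2\im\big\langle\nabla(S_kF(u)-F(S_ku)),\nabla S_ku\big\rangle
-2\im\big\langle F(S_ku),S_kF(u)\big\rangle .
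$$
This tends to zero in $L^1_{\rm loc}$ as $k\to\infty$, by \eqref{class} and
dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By time reversal it is enough to consider positive times. Let $u$ be the maximal
solution, defined on $[0,T)$. It is bounded in $H^1$ by the conservation laws.

Suppose that $T<\infty$. Let $\chi$ be smooth, equal to $0$ near the origin and to
$1$ near infinity. Then $\frac d{dt}\int\chi(x/\lambda)|u|^2=O(1/\lambda)$, so the
mass is tight on $[0,T)$. By Rellich's theorem there are $t_n\to T$ and
$u^*\in H^1_0$ such that $u(t_n)\to u^*$ in $L^2$. Let $w$ be the solution with
$w(T)=u^*$, defined on $[T-\tau,T+\tau]$ for some small $\tau$. Theorem
\ref{Stab} gives
$$
\sup_{[T-\tau,t_n]}\|u-w\|_2\le C\|u(t_n)-w(t_n)\|_2\longrightarrow0,
$$
with $C$ independent of $n$. Thus $u=w$ on $[T-\tau,T)$, and $w$ extends $u$
beyond $T$. This contradiction shows that $u$ is global.

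Next let $u_n(0)\to u(0)$ in $H^1_0$. Then $E(u_n)\to E(u)$, and by Theorem
\ref{Stab} $u_n\to u$ in $L^2$, locally uniformly in time. If $t_n\to t$, then
$u_n(t_n)\to u(t)$ in $L^2$ and weakly in $H^1_0$. Both terms of the energy are
lower semicontinuous and their sum converges, so
$\|\nabla u_n(t_n)\|_2\to\|\nabla u(t)\|_2$. The convergence is therefore strong
in $H^1$, and (i) is proved.

\smallskip
We now prove (ii) when $f'(0)=0$. By Theorem \ref{ThPV}, $u\in L^4(\R;L^8)$. We
split $F(u)$ at a large constant height $A$. Then $|L|\le C|u|^4$, so
$L\in L^1(\R;L^2)$. Proposition \ref{Pmain} with $j=0$ gives $H\in L^1(\R;L^1)$.
It follows that $S_ke^{-it\Delta}u(t)$ converges in $L^2$ for every $k$. Since
$\|(1-S_k)u\|_2\le Br_k$, there is $u_+\in H^1_0$ such that
\begin{equation}\label{L2scat}
\|u(t)-e^{it\Delta}u_+\|_2\longrightarrow0 .
\end{equation}

Let $w$ be the solution given by Lemma \ref{Lloc}(b) for $\phi=u_+$, and let
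$d=u-w$. Then $\|d(t)\|_2\to0$. We use Proposition \ref{Pdiff} on $I=[T,T']$, and
write $o(1)$ for quantities which tend to zero as $T\to\infty$, uniformly in $T'$.
In particular $m=o(1)$ and $\|F(w)\|_{L^1H^1}=o(1)$.

At the times when $\|w\|_\infty\ge1$, \eqref{lip} gives
$\|L-F(w)\|_2\lesssim m\|w\|_\infty^4e^{K\|w\|_\infty^2}$. At the other times
$A\le a_1+8$, and
$$
|L-F(w)|\lesssim\big(|w|^4+\min(|d|,1)^4\big)|d|\le|w|^4|d|+|d|^4 .
$$
By Lemma \ref{Lloc}(b) and Proposition \ref{Pdiff}(b),
$$
\Psi\le o(1)m+C\|d\|_{L^4L^8}^4\le o(1)m+Cm^2(m+\Psi).
$$
Hence $\Psi\le m/8$ if $T$ is large, and Proposition \ref{Pdiff}(a) gives
$m\le2\|d(T')\|_2$. Letting $T'\to\infty$ we find that $u=w$ on $[T,\infty)$. All
the conclusions of (ii) now follow from Lemma \ref{Lloc}(b).

\smallskip
Finally assume that $\Omega=\R^2$ and $c_0=f'(0)>0$. By Dodson's theorem
\cite{D} and the Strichartz estimates, there is $\mathcal D\ge1$ such that every
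solution of
\begin{equation}\label{cubic}
i\partial_tU+\Delta U=c_0|U|^2U
\end{equation}
with mass at most $M(u)$ is global and satisfies
$\|U\|_{L^3(\R;L^6)}\le\mathcal D$. We claim that
$\|u\|_{L^3([T,\infty);L^6)}\le2\mathcal D$ for large $T$. By continuity it is
enough to assume this bound on $I=[T,T']$ and to improve it to
$\mathcal D+1/2$.

Let $\mu=r_j$ be small. In what follows the constants depend on $\mathcal D$, but
not on $j$, $T$ or $T'$. Choose a constant height
$A\ge\max(a_*,8\sup_t\|S_{2j}u\|_\infty)$. We have
$|L-c_0|u|^2u|\le C(A)|u|^4$, so by Theorem \ref{ThPV} we can choose $T$, depending
on $j$, such that $\|L-c_0|u|^2u\|_{L^1L^2}\le\mu$. Then
$\|L\|_{L^1L^2}\lesssim1$, and Proposition \ref{Pmain} at the scale
$r_{2j}=\mu^2$ gives $\|H\|_{L^1L^1}\lesssim\mu^2$. By Lemma \ref{Llong},
$$
\|u-S_ju\|_{L^3L^6}+\|u-S_{2j}u\|_{L^3L^6}\lesssim\mu^{2/3}.
$$
Thus $L=c_0|S_ju|^2S_ju+O(\mu^{2/3})$ in $L^1L^2$. The gradient of
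$|S_ju|^2S_ju$ is $O(\mu^{-1})$ in $L^1L^2$, and hence
$\|(1-S_{2j})L\|_{L^1L^2}\lesssim\mu^{2/3}$. A second application of Proposition
\ref{Pmain} gives
$$
\|S_{2j}H\|_{L^1L^2}\lesssim\mu^{-2}\|H\|_{L^1L^1}\lesssim\mu^{2/3}.
$$
So $S_{2j}u$ solves \eqref{cubic} on $I$ up to an error $O(\mu^{2/3})$ in
$L^1L^2$.

Let $U$ be the exact solution of \eqref{cubic} with $U(T)=S_{2j}u(T)$. Cut $I$
into $O(1)$ intervals on which $U$ and $S_{2j}u$ are both small in $L^3L^6$. The
Strichartz estimate on these intervals gives
$\|S_{2j}u-U\|_{L^3L^6}\lesssim\mu^{2/3}$. Therefore
$\|u\|_{L^3L^6}\le\mathcal D+C\mu^{2/3}$, and the claim follows by taking $j$
large.

In particular $L\in L^1L^2$ and $H\in L^1L^1$ on $[T,\infty)$, and \eqref{L2scat}
follows as before. We define $w$ and $d$ as above, and return to the setting of
Proposition \ref{Pdiff}. The only change is at the times when $\|w\|_\infty<1$,
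where now $|L-F(w)|\lesssim(|u|^2+|w|^2)|d|$. Since $u$ and $w$ belong to
$L^3L^6$, Proposition \ref{Pdiff}(b) gives
$$
\Psi\le o(1)\big(m+\|d\|_{L^3L^6}\big)\le o(1)(m+\Psi).
$$
We conclude again that $u=w$ for large times.
\end{proof}

\begin{remark}
Star--shapedness was used only through Theorem \ref{ThPV}. Outside any
non--trapping obstacle, if $f'(0)=0$, the proof shows that every solution which
belongs to $L^4(\R;L^8)$ scatters. Whether this always holds is essentially the
question raised in \cite[Remark 1]{PV2}, and we do not settle it. Nor do we obtain
a bound for $\|u\|_{L^4L^\infty}$ in terms of $M$ and $E$ alone, because Lemma
\ref{Lloc} depends on the profile of the datum.
\end{remark}

\end{document}
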